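\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{fact}{Fact}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{corollaryB}{Corollary~B}
\newtheorem*{corollaryC}{Corollary~C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}

\title{A Noether--Lefschetz theorem for small sections}
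\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a generically smooth projective arithmetic variety of odd relative dimension, almost every strictly small section of a high power of an ample Hermitian line bundle defines a hypersurface whose middle-dimensional cycle classes all come from the ambient cohomology. We deduce this from a Noether--Lefschetz theorem modulo $p^2$ for a fixed prime $p$.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In Arakelov geometry, the role of a linear system is played by the finite set of sections of norm less than one. For each classical theorem on general hypersurface sections, one can ask whether this set is large enough for the theorem to survive. For Bertini's theorems the answer is known.

\begin{fact}[{\cite[\S1.2]{Charles}}]
Let $\overline{L}$ be an ample Hermitian line bundle on a generically smooth projective arithmetic variety $X$ of dimension at least two. Among the sections $s\in H^0(X,L^d)$ with $\|s\|_{\sup}\leq 1$, the proportion of those such that
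\begin{enumerate}
\item[\textup{(1)}] $\div(s)_{\QQ}$ is smooth and
\item[\textup{(2)}] $\div(s)$ is irreducible
\end{enumerate}
tends to $1$ as $d\to\infty$.
\end{fact}

We settle the corresponding problem for the Noether--Lefschetz theorem, which says that a very general hypersurface of large degree in a variety of dimension $2m+1$ has no new cycle classes of codimension $m$. Here the locus to be avoided is a countable union of subvarieties, of unbounded degrees.

Over $\QQ$, the known general results concern one degree at a time. Terasoma \cite{Terasoma} and Andr\'e \cite{Andre} obtain members of a family with no new cycles from Hilbert's irreducibility theorem, and Maulik and Poonen \cite{MP} prove that the locus where the Picard number jumps is $p$-adically nowhere dense. Neither statement is uniform in $d$, so neither yields a small section. Explicit surfaces of Picard number one in $\PP^3$ were given by Shioda \cite{Shioda} and van Luijk \cite{vL}.

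Our main theorem is uniform in $d$ and uses only two $p$-adic digits of the equation. Fix an integer $m\geq 1$ and put $n:=2m+1$. If $Y$ is a smooth ample divisor on a smooth projective variety $X$ of dimension $n$ over a field $F$, and $\ell$ is a prime invertible in $F$, we put
\[
 \Van_\ell(Y):=\Coker\bigl(H^{2m}(X_{\overline F},\QQ_\ell(m))\to H^{2m}(Y_{\overline F},\QQ_\ell(m))\bigr).
\]
By a \emph{Tate class} we mean a vector fixed by an open subgroup of the absolute Galois group of $F$. Every algebraic cycle on $Y_{\overline F}$ gives such a class.

\begin{theoremA}
Let $p\geq m+2$ be a prime, let $X$ be a smooth projective $\ZZ_p$-scheme, and let $L$ be an ample line bundle on $X$. Assume that
\begin{itemize}
\item the fibers of $X$ are geometrically connected of dimension $2m+1$, and
\item all the modules $H^j(X,\Omega^i_{X/\ZZ_p})$ are torsion-free.
\end{itemize}
Call a section $f\in H^0(X,L^d)$ exceptional if
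\begin{enumerate}
\item[\textup{(1)}] $\div(f)$ is smooth over $\ZZ_p$ of relative dimension $2m$, and
\item[\textup{(2)}] $\Van_p(\div(f)_{\QQ_p})$ contains a nonzero Tate class.
\end{enumerate}
Then the proportion of the classes in $H^0(X,L^d)\otimes\ZZ/p^2\ZZ$ that contain an exceptional section is $O(d^{-2m}(\log d)^3)$ as $d\to\infty$.
\end{theoremA}

Letting $p$ grow after $d$, we obtain the arithmetic Noether--Lefschetz theorem.

\begin{corollaryB}
Let $X$ be a projective arithmetic variety such that $X_\QQ$ is smooth of dimension $2m+1$, and let $\overline L$ be an ample Hermitian line bundle on $X$. Among the sections $s\in H^0(X,L^d)$ with $\|s\|_{\sup}<1$, the proportion of those such that
\begin{enumerate}
\item[\textup{(1)}] $Y:=\div(s)_{\QQ}$ is smooth,
\item[\textup{(2)}] the class in $H^{2m}(Y(\CC),\ZZ)$ of every algebraic cycle of codimension $m$ on $Y_\CC$ is the restriction of an integral Hodge class on $X(\CC)$, and
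\item[\textup{(3)}] if $m=1$, the restriction $\Pic(X_\CC)\to\Pic(Y_\CC)$ is bijective
\end{enumerate}
tends to $1$ as $d\to\infty$.
\end{corollaryB}

Keeping $p$ fixed, we obtain hypersurfaces of every even dimension that satisfy the Tate conjecture at $p$ and whose coefficients do not grow with the degree.

\begin{corollaryC}
Let $p\geq m+2$ be a prime, and let $\mathcal A\subset\ZZ$ be a complete system of residues modulo $p^2$. For every sufficiently large $d$, more than half of the forms of degree $d$ in $2m+2$ variables with coefficients in $\mathcal A$ define a smooth hypersurface $Y\subset\PP^{2m+1}_\QQ$ such that
\begin{enumerate}
\item[\textup{(1)}] every Tate class in $H^{2m}(Y_{\overline\QQ},\QQ_p(m))$ is a multiple of the class of a linear section, and
\item[\textup{(2)}] every $m$-dimensional subvariety of $Y_\CC$ has degree divisible by $d$.
\end{enumerate}
\end{corollaryC}

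The proof compares two estimates. A Tate class produces an eigenvector of the crystalline Frobenius inside the Hodge filtration. In Section~\ref{sec:mult} we show that, for almost all $f$ modulo $p$, the relevant eigenspaces have dimension $o(d^m)$. In Section~\ref{sec:rank} we show that each such vector imposes at least a constant times $d^m$ conditions on the next digit of $f$. Obstructions to lifting from characteristic $p$ were applied to individual surfaces by Elsenhans and Jahnel \cite{EJ} and by Costa and Sert\"oz \cite{CS}.

\subsection*{Notation and conventions}

An arithmetic variety is an integral scheme, flat and of finite type over $\ZZ$. Ampleness of $\overline L$ is meant in the sense of Zhang \cite{Zhang}. We use only that $L$ is ample and that, for some $\varepsilon>0$ and all large $d$, the lattice $H^0(X,L^d)$ has a basis of supremum norms at most $\exp(-\varepsilon d)$ (see \cite[\S2.1]{Charles}).

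Given a smooth projective variety $X$ over a field, with tangent bundle $\Theta_X$, canonical bundle $\omega_X$ and an ample line bundle $L$, we fix an integer $a\geq 1$ such that the following hold for all $r,r'\geq a$: the bundle $L^r$ is very ample, $H^1(X,L^r)=0$, the bundle $\Theta_X\otimes L^r$ is globally generated, and
\[
 H^0(L^r)\otimes H^0(\mathcal F\otimes L^{r'})\to H^0(\mathcal F\otimes L^{r+r'})
\]
is surjective for $\mathcal F=\mathcal O_X$ and $\mathcal F=\omega_X$. We embed $X$ in $\PP^N$ by $L^a$ and write $S=\bigoplus_j S_j$ for the homogeneous coordinate ring of $\PP^N$. The degree and the Hilbert function $h_V$ of a closed subscheme $V$ refer to this embedding. The integer $d$ is always sufficiently large, and implied constants never depend on $d$ or on the section.

\section{Frobenius eigenvalues with multiplicity estimate}\label{sec:mult}

Throughout this section, $X$ is a smooth, projective, geometrically connected variety of dimension $n=2m+1$ over a fixed finite field $\FF_q$, and $L$ is ample. We choose $f\in H^0(X,L^d)$ uniformly at random and write $Y$ for its zero scheme.

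Suppose that $Y$ is a smooth divisor. By Deligne \cite{Deligne}, the characteristic polynomial of the geometric Frobenius on $\Van_\ell(Y)$ has rational coefficients and roots of absolute value one. Let $\mu_r(f)$ be the multiplicity of a primitive $r$-th root of unity as a root. The dimension $b$ of $\Van_\ell(Y)$ is determined by the Euler characteristic of $Y$, so it is independent of $f$ and is $O(d^n)$.

\begin{theorem}\label{thm:mult}
Let $\delta>0$. The probability that $Y$ is a smooth divisor and $\mu_r(f)\geq\delta d^m$ for some $r$ is $O(d^{-2m}(\log d)^3)$.
\end{theorem}

We use the explicit formula, as Brumer \cite{Brumer} did for ranks of elliptic curves. This requires the fluctuations of $\#Y(\FF_{q^k})$. For fixed $k$ they are accessible to Poonen's sieve \cite{Poonen,BK}, but we need $k$ as large as a multiple of $d^{m+1}$. In that range closed points need not impose independent conditions on $f$, and we begin by locating those that do not.

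\begin{lemma}\label{lem:growth}
Let $V\subseteq X$ be an integral closed subscheme, and let $e,J\geq1$. Then $h_V(Je)\geq Jh_V(e)/2$, unless $V$ is a closed point and $h_V(Je)=\deg V$.
\end{lemma}

\begin{proof}
We use the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}: nonzero finite-dimensional subspaces $A,B$ of a field extension of $\FF_q$ satisfy
\[
 \dim AB\geq\dim A+\dim B-\dim H,
\]
where $AB$ is the span of the products and $H$ is the finite field $\{z\mid zAB\subseteq AB\}$.

Take a coordinate $x_0$ not vanishing on $V$, and let $U\subseteq\FF_q(V)$ be the image of $S_e/x_0^e$. Then $1\in U$ and $\dim U^j=h_V(je)$. For $1\leq j<J$, let $H$ be the stabilizer of $U^{j+1}$. If $U\subseteq H$, then $U^{j+1}=H=\FF_q[U]$, which is the excluded case. Otherwise $\dim HU\geq2\dim H$, and the theorem applied to $U^j$ and $HU$ gives $\dim U^{j+1}\geq\dim U^j+\frac12\dim U$. The lemma follows by summing over $j$.
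\end{proof}

We say that an integral closed subscheme of $X$ is \emph{$e$-cut} if it is an irreducible component of the common zero set in $X$ of some forms of degree $e$.

\begin{lemma}\label{lem:count}
There is an integer $C\geq1$ such that, for all $e\geq2$ and $t\geq0$, every $e$-cut subscheme has degree at most $e^C$, and at most $e^Cq^{Ct}$ of the $e$-cut subschemes $V$ satisfy $h_V(e)\leq t$.
\end{lemma}

\begin{proof}
Given an $e$-cut $V$ with $h_V(e)\leq t$, we construct a chain of integral subschemes $X=V_0\supsetneq V_1\supsetneq\cdots$ ending at $V$. If $V_i\neq V$, then some form of degree $e$ vanishes on $V$ and not on $V_i$. Take a form with these two properties of least degree $e_i\leq e$, and let $V_{i+1}$ be a component of its zero set in $V_i$ that contains $V$. There are at most $n$ steps, and $\deg V_i\leq e^i\deg X$. The minimality of $e_i$ gives
\[
 h_{V_i}(e_i)\leq(N+1)h_{V_i}(e_i-1)=(N+1)h_V(e_i-1)\leq(N+1)t.
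\]
Hence, once $V_i$ is known, there are at most $e$ choices for $e_i$, at most $q^{(N+1)t}$ choices for the restriction of the form to $V_i$, and at most $e\deg V_i$ choices for the component.
\end{proof}

We set
\[
 J:=8C,\qquad e:=\lfloor d/(3aJ)\rfloor,\qquad D:=Je,
\]
and call a closed point $x\in X$ \emph{free} if $h_x(D)=\deg x$. All closed points of degree at most $D$ are free.

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item[\textup{(1)}] For free points $x$, the events $f(x)=0$ have probability $q^{-\deg x}$ and are pairwise independent.
\item[\textup{(2)}] A closed point of degree $k$ that is not free lies on an $e$-cut subscheme $V$ with $h_V(e)\leq 2k/J$.
\item[\textup{(3)}] With probability $1-O(q^{-e})$, the scheme $Y$ contains no $e$-cut subscheme of positive dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Let $x\neq x'$ be free. The ideal sheaf of $x$ in $\PP^N$ is $(D+1)$-regular, so a form of degree $D+1$ vanishes at $x$ and not at $x'$, and vice versa. Multiplying these forms by $S_D$, we see that $S_{2D+1}$ restricts surjectively to $x\sqcup x'$. So does $H^0(L^d)$, because $L^{d-a(2D+1)}$ is globally generated.

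(2): If $x$ is not free, then $k>h_x(D)\geq Jh_x(e)/2$ by Lemma~\ref{lem:growth}. Let $V\ni x$ be a component of the common zero set in $X$ of all forms of degree $e$ vanishing at $x$. Then $h_V(e)=h_x(e)$.

(3): Multiplying $S_D$ by a section of $L^{d-aD}$ that does not vanish on $V$, we see that $V\subseteq Y$ has probability at most $q^{-h_V(D)}\leq q^{-4Ch_V(e)}$. Since $h_V(e)>e$, Lemma~\ref{lem:count} bounds the total by $\sum_{t>e}e^Cq^{-3Ct}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Fix $\kappa>0$ such that $K:=\lceil\kappa d^{m+1}\rceil$ satisfies
\begin{equation}\label{eq:K}
 b\leq\delta d^mK/4
\end{equation}
for all large $d$. We write $Q:=q^k$. Let $Z_k$ be the union of the $e$-cut subschemes $V$ with $\dim V\leq m$ and $h_V(e)\leq2k/J$. There are at most $e^CQ^{1/4}$ of them. The section $f^a$ is the restriction of a form of degree $d$. Hence, on the event of Lemma~\ref{lem:free}(3), B\'ezout's theorem gives
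\begin{equation}\label{eq:Z}
 \#Z_k(\FF_Q)\leq d^{O(1)}Q^{m+1/4},\qquad \#(Y\cap Z_k)(\FF_Q)\leq d^{O(1)}Q^{m-3/4}.
\end{equation}

An integral subscheme $V$ of dimension $v$ satisfies
\[
 h_V(e)\geq\sum_{0\leq i<\min\{\deg V,\,e+1\}}\binom{e-i+v}{v},
\]
as one sees by projecting $V_{\overline\FF_q}$ birationally to a hypersurface (see \cite{Sombra}). Suppose that $h_V(e)\leq2k/J$. If $k\leq d^{7/4}$, it follows that $v\leq m$. If $k<K$, it follows that either $v\leq m$, or $v=m+1$ and $\deg V\leq\Delta$, with $\Delta$ independent of $d$. Let $T$ be the union of the finitely many integral closed subschemes of $X$ of dimension $m+1$ and degree at most $\Delta$. We may assume that $T\neq\emptyset$. By Lemma~\ref{lem:free}(2), a closed point of degree $k<K$ that is not free lies in $T\cup Z_k$, and it lies in $Z_k$ if $k\leq d^{7/4}$.

The components of $T$ are $e$-cut for large $d$. Thus $Y\cap T$ has pure dimension $m$ on the event of Lemma~\ref{lem:free}(3). Let $c_k(W)$ denote the number of geometric irreducible components of a scheme $W$ that are defined over $\FF_Q$. The set $Y\cap T$ is defined in $\PP^N$ by boundedly many forms of degree at most $d$, so its Betti numbers are $d^{O(1)}$ by \cite{KatzBetti}. Deligne's bounds then give
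\begin{equation}\label{eq:LW}
 \#(Y\cap T)(\FF_Q)=c_k(Y\cap T)Q^m+O(d^{O(1)}Q^{m-1/2}).
\end{equation}

\begin{claim}\label{claim:comp}
With probability $1-O(d^{-2m})$, the event of Lemma~\ref{lem:free}\textup{(3)} occurs and $c_k(Y\cap T)=c_k(T)$ for all $k\geq1$.
\end{claim}

\begin{proof}
First let $\sqrt d\leq k\leq d^{7/4}$. The set $A_k$ of closed points of degree $k$ in $T\setminus Z_k$ consists of free points. Discarding $Z_k$ by \eqref{eq:Z}, and also the points over proper subfields of $\FF_Q$, we obtain
\begin{align*}
 k\,\#A_k&=c_k(T)Q^{m+1}+O(d^{O(1)}Q^{m+1/2}),\\
 \#(Y\cap T)(\FF_Q)&=k\,\#(A_k\cap Y)+O(d^{O(1)}Q^{m-1/2}).
\end{align*}
By Lemma~\ref{lem:free}(1), the variable $k\,\#(A_k\cap Y)$ has mean $k\,\#A_k/Q$ and variance $O(kQ^m)$. It is therefore within $Q^m/2$ of its mean, except with probability $O(kQ^{-m})$. Comparing with \eqref{eq:LW}, we get $|c_k(Y\cap T)-c_k(T)|<1$. Hence the equality holds in this whole range, with the required probability.

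Both $T$ and $Y\cap T$ have at most $B:=d\deg T$ geometric components. For either of them, $c_k=\sum_{\nu\mid k,\ \nu\leq B}\nu n_\nu$, where $n_\nu$ counts the Galois orbits of $\nu$ components. If $k<\sqrt d$, take a prime $l$ with $B<l\leq2B$. Then $c_k=c_{kl}$, and $kl$ is in the range just treated. So the equality holds for all $k\leq B$. This determines the $n_\nu$, and hence all the $c_k$.
\end{proof}

For smooth $Y$, let $t_k$ be the trace of the $k$-th power of Frobenius on $\Van_\ell(Y)$. By weak Lefschetz and duality, $H^i(Y_{\overline\FF_q})$ is $H^i(X_{\overline\FF_q})$ for $i<2m$ and is $H^{i+2}(X_{\overline\FF_q})(1)$ for $i>2m$. The trace formula thus reads
\begin{equation}\label{eq:trace}
 t_k=Q^{-m}\bigl(\#Y(\FF_Q)-\#X(\FF_Q)/Q\bigr)+O(1).
\end{equation}

Let $k\leq\sqrt d$. All points of degree dividing $k$ are free, so $\#Y(\FF_Q)$ has mean $\#X(\FF_Q)/Q+O(Q^m)$ and variance $O(kQ^{2m})$. If we put $t_k:=0$ when $Y$ is not a smooth divisor, then $|t_k|$ has mean $O(\sqrt k)$. By Markov's inequality,
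\begin{equation}\label{eq:small}
 \sum_{k\leq\sqrt d}|t_k|\leq\delta d^mK/16
\end{equation}
with probability $1-O(d^{-2m})$.

Next let $\sqrt d<k<K$. Let $P_k$ be the set of closed points of degree $k$ outside $T\cup Z_k$, and define, for every $f$,
\[
 \xi_k:=kQ^{-m}\bigl(\#(P_k\cap Y)-\#P_k/Q\bigr).
\]
By Lemma~\ref{lem:free}(1), the $\xi_k$ have mean zero and variance $O(k)$, and they are pairwise uncorrelated. Moreover $\#X(\FF_Q)=k\,\#P_k+O(Q^{m+1})$. Suppose that $Y$ is smooth and that the event of Claim~\ref{claim:comp} occurs. Then $Y\cap(T\cup Z_k)$ has $O(Q^m)$ points over $\FF_Q$, by \eqref{eq:Z} and \eqref{eq:LW}. By \eqref{eq:trace}, the number of points of $Y$ over proper subfields of $\FF_Q$ is at most $\sum_{j\leq k/2}O(q^{2mj}+bq^{mj})=O(Q^m)$. Consequently
\begin{equation}\label{eq:large}
 t_k=\xi_k+O(1).
\end{equation}

The Fej\'er kernel $\sum_{|k|<K}(1-|k|/K)z^k$ is nonnegative on the unit circle and equals $K$ at $z=1$. We evaluate it at $\alpha/\zeta$, sum over the Frobenius eigenvalues $\alpha$, and average over the primitive $r$-th roots of unity $\zeta$. This gives
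\[
 K\mu_r(f)\leq b+2\sum_{k=1}^{K-1}(1-k/K)\gamma_r(k)t_k,
\]
where $\gamma_r(k)\in[-1,1]$ is the average of $\zeta^k$. In view of \eqref{eq:K}, \eqref{eq:small} and \eqref{eq:large}, the inequality $\mu_r(f)\geq\delta d^m$ implies
\[
 \Xi_r:=\sum_{\sqrt d<k<K}(1-k/K)\gamma_r(k)\xi_k\geq\delta d^mK/4.
\]
By orthogonality, $\sum_{k\bmod r}\gamma_r(k)^2=r/\varphi(r)$, where $\varphi$ is Euler's function. Hence $\Xi_r$ has variance $O(K(K+r)/\varphi(r))$, and the last inequality has probability
\[
 O\bigl(d^{-2m}(1+r/K)/\varphi(r)\bigr).
\]
Since $\varphi(r)\mu_r(f)\leq b$, only the $r$ with $\varphi(r)\leq K$ occur. As $r/\varphi(r)=O(\log 2r)$, these satisfy $r=O(K\log d)$, and the sum of $1/\varphi(r)$ over them is $O((\log d)^2)$. Summing over $r$ proves the theorem.
\end{proof}

\section{Infinitesimal Noether--Lefschetz theorem with rank estimate}\label{sec:rank}

Now let $X$ be a smooth connected projective variety of dimension $n=2m+1$ over an algebraically closed field $\kk$ of any characteristic, and let $L$ be ample. Let $f\in H^0(X,L^d)$ define a smooth divisor $Y$. We put
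\[
 \Van^i(Y):=\Coker\bigl(H^{2m-i}(X,\Omega^i_X)\to H^{2m-i}(Y,\Omega^i_Y)\bigr).
\]
For $G\in H^0(X,L^d)$, let $\theta(G)\in H^1(Y,\Theta_Y)$ be the Kodaira--Spencer class of the family $f+tG$.

\begin{theorem}\label{thm:rank}
There is a constant $c>0$, depending only on $X$ and $L$, such that the following hold for all large $d$ and all smooth $Y$ as above.
\begin{enumerate}
\item[\textup{(1)}] The restriction $H^j(X,\Omega^i_X)\to H^j(Y,\Omega^i_Y)$ is bijective for $i+j<2m$ and injective for $i+j=2m$.
\item[\textup{(2)}] Cup product with $\theta(G)$ induces a map $\Van^m(Y)\to\Van^{m-1}(Y)$. For each nonzero $\lambda\in\Van^m(Y)$, the linear map $G\mapsto\theta(G)\lambda$ has rank at least $cd^m$.
\end{enumerate}
\end{theorem}

For complex projective space, such estimates are due to Green \cite{Green88} and Voisin \cite{Voisin} when $m=1$, and to Otwinowska \cite{Otw} in general. We combine Green's description of the cohomology \cite{Green85} with an argument on Gorenstein algebras like Otwinowska's. We give the details because the characteristic may divide $d$.

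\begin{proof}
(1): Let $\Sigma$ be the bundle of differential operators of order at most one on $L^d$. It is an extension of $\Theta_X$ by $\mathcal O_X$. Since $Y$ is smooth, evaluation at $f$ gives an exact sequence
\begin{equation}\label{eq:atiyah}
 0\to\Theta_X(-\log Y)\to\Sigma\to L^d\to0.
\end{equation}
Regard the surjection as a section $\eta$ of $\Sigma^\vee\otimes L^d$. Exterior multiplication by $\eta$ defines a complex
\[
 C_i:=\Bigl[L^{-(i+1)d}\to\Sigma^\vee\otimes L^{-id}\to\dots\to{\textstyle\bigwedge^i}\Sigma^\vee\otimes L^{-d}\Bigr]
\]
in degrees $-i,\dots,0$, which resolves
\[
 \mathcal K^i:=\Omega^i_X(\log Y)(-Y)=\Ker(\Omega^i_X\to\Omega^i_Y).
\]
Each term is an extension of bundles $\Omega_X^s\otimes L^{-td}$ with $t\geq1$. By Serre's vanishing theorem and duality, it has cohomology only in degree $n$. Therefore $H^j(\mathcal K^i)=0$ for $i+j<n$, which proves (1). We also obtain injections
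\begin{equation}\label{eq:inj}
 \Van^i(Y)\hookrightarrow H^{n-i}(\mathcal K^i)\hookrightarrow H^n(L^{-(i+1)d}),
\end{equation}
and the image is killed by $\eta$ if $i\geq1$.

(2): The class $\theta(G)$ is the restriction of the coboundary $\widetilde\theta(G)\in H^1(\Theta_X(-\log Y))$ of $G$ in \eqref{eq:atiyah}. Contraction with $\Theta_X(-\log Y)$ acts compatibly on $\mathcal K^i$, $\Omega^i_X$ and $\Omega^i_Y$. So cup product descends to the cokernels, and it commutes up to sign with the first map in \eqref{eq:inj}.

This contraction lifts to a pairing of complexes $[\Sigma\to L^d]\otimes C_m\to C_{m-1}$. Up to signs, $\Sigma$ acts in degree zero by interior product, and $L^d$ acts in degree one by multiplication (by zero on the term $C_m^0$). Compatibility with the differentials is the identity
\[
 \iota_v(\eta\wedge w)+\eta\wedge\iota_vw=v(f)w.
\]
The class $\widetilde\theta(G)$ is represented by $\pm G$ in degree one. Hence, under \eqref{eq:inj}, cup product with $\theta(G)$ becomes multiplication by $\pm G$.

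By Serre duality, $\lambda$ is thus a nonzero linear form on $H^0(\omega_X\otimes L^{(m+1)d})$ such that
\begin{equation}\label{eq:jac}
 \lambda(v(f))=0\quad\text{for all }v\in H^0(\Sigma\otimes\omega_X\otimes L^{md}),
\end{equation}
and we must estimate the rank of $(G,P)\mapsto\lambda(GP)$ on $H^0(L^d)\times H^0(\omega_X\otimes L^{md})$.

Write $d=au+r$ and $md=au'+r'$ with $a\leq r,r'<2a$. Then $u'\geq mu$, so $\sigma:=u+u'\geq(m+1)u$. By the choice of $a$, there are $g\in H^0(L^r)$ and $w\in H^0(\omega_X\otimes L^{r'})$ such that $\lambda'(P):=\lambda(gwP)$ is nonzero on $S_\sigma$. Define a homogeneous ideal $I\subset S$ by
\[
 I_j:=\{P\in S_j\mid\lambda'(PS_{\sigma-j})=0\},
\]
and put $h(j):=\dim S_j/I_j$. Then $h(j)=h(\sigma-j)$ and $h(\sigma)=1$, and the rank in question is at least $h(u)$.

The ideal $I$ contains the ideal of $X$. By \eqref{eq:jac}, it also contains every form of degree $u+3$ whose restriction to $X$ is $v(f)$ for some $v\in H^0(\Sigma\otimes L^{3a-r})$. The bundle $\Sigma\otimes L^{3a-r}$ is globally generated, so $I_{u+3}$ has no base point in $\PP^N$.

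Put $j:=\lfloor u/(2N+2)\rfloor$. Suppose that the base locus of $I_j$ has dimension less than $m$. Then $N+1-m$ general elements of $I_j$ and $m$ general elements of $I_{u+3}$ form a regular sequence. The quotient of $S$ by this sequence has top degree
\[
 (N+1-m)(j-1)+m(u+2)<(m+1)u\leq\sigma,
\]
contrary to $h(\sigma)=1$. So the base locus has dimension at least $m$, and
\[
 h(\sigma-j)=h(j)\geq\binom{j+m}{m}.
\]

Finally, $h(t)/\dim S_t$ is nonincreasing in $t$. To see this, replace $I$ by an initial ideal. Choose a monomial $x^\alpha$ of degree $t$ uniformly, and multiply it by $x_i$ with probability $(\alpha_i+1)/(t+N+1)$. The product is uniform in degree $t+1$, and it lies in the ideal whenever $x^\alpha$ does. Since $u\leq\sigma-j$, we conclude that
\[
 h(u)\geq\binom{j+m}{m}\frac{\dim S_u}{\dim S_{\sigma}}\geq cd^m.\qedhere
\]
\end{proof}

\section{Proofs}

Theorem~A will follow from Theorems~\ref{thm:mult} and \ref{thm:rank} with the help of two lemmas. The first bounds the degree of a bad locus in order to avoid it on a grid, a device that Moriwaki \cite{Moriwaki} and Ikoma \cite{Ikoma} applied to the locus of singular sections. Our grid has only $p$ points on a side, so we have to use the codimension as well.

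\begin{lemma}\label{lem:grid}
Let $\Gamma$ be an $\FF_p$-vector space of dimension $g$, and let $W,U$ be finite-dimensional vector spaces over $\kk:=\overline\FF_p$. Let $\alpha:W\to U$ be linear, let $\beta:\Gamma_\kk\times W\to U$ be bilinear, and let $R\geq1$ be an integer. Then there are at most $2^Rp^{g+\dim W-R}$ elements $G\in\Gamma$ for which some $w\in W$ satisfies
\[
 \alpha(w)=\beta(G,w)\quad\text{and}\quad\operatorname{rank}\beta(\,\cdot\,,w)\geq R.
\]
\end{lemma}

\begin{proof}
We may assume that such elements exist. Choose a vector $w_G$ for each of them, and choose a linear map $\pi:U\to\kk^R$ such that the finitely many maps $\pi\beta(\,\cdot\,,w_G)$ are all surjective. Let $P$ be the space of lines in $W$, and let $P^\circ\subseteq P$ be the open set on which $\pi\beta(\,\cdot\,,w)$ is surjective. The equations $\pi\alpha(w)=\pi\beta(G,w)$ define a subvariety of codimension $R$ in $P^\circ\times\mathbb A^g$, which is an affine bundle over $P^\circ$. Its closure $Z\subseteq P\times\PP^g$ is an irreducible component, of the expected dimension, of an intersection of $R$ divisors of bidegree $(1,1)$.

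Let $Z'\subseteq\PP^g$ be the image of $Z$. Its dimension $s$ is at most $g+\dim W-R$. Put $t:=\dim Z-s$, and let $h_1,h_2$ be the hyperplane classes of the two factors. B\'ezout's inequality gives
\[
 \deg Z'\leq h_1^th_2^s\cdot[Z]\leq h_1^th_2^s(h_1+h_2)^R\leq2^R.
\]
An affine $\kk$-variety of dimension $s$ has at most its degree times $p^s$ points with coordinates in $\FF_p$. This follows by induction on $s$, slicing along the $p$ values of a nonconstant coordinate. Apply it to $Z'\cap\mathbb A^g$.
\end{proof}

In the second lemma, $X$, $L$ and $p$ are as in Theorem~A, and $\kk=\overline\FF_p$. Let $f\in H^0(X,L^d)$ be such that $Y=\div(f)$ is smooth over $\ZZ_p$ of relative dimension $2m$. We put
\[
 M:=\Coker\bigl(H^{2m}_{\mathrm{dR}}(X/\ZZ_p)\to H^{2m}_{\mathrm{dR}}(Y/\ZZ_p)\bigr)
\]
and write $F^i_f\subseteq M$ for the image of the Hodge filtration. By the comparison with crystalline cohomology \cite[\S7]{BO}, the module $M$ and its $\ZZ_p$-linear Frobenius $\Phi$ depend only on $f$ modulo $p$.

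\begin{lemma}\label{lem:crys}
\begin{enumerate}
\item[\textup{(1)}] The modules $F^i_f/F^{i+1}_f$ are free, and $(F^i_f/F^{i+1}_f)\otimes\kk=\Van^i(Y_\kk)$.
\item[\textup{(2)}] We have $\Phi(F^i_f)\subseteq p^iM$ for $i\leq m+1$. The characteristic polynomial of $p^{-m}\Phi$ is that of Frobenius on $\Van_\ell(Y_{\FF_p})$ for $\ell\neq p$.
\item[\textup{(3)}] Let $f'=f+pG$. Every $\lambda\in F^m_{f'}$ has the form $\lambda_0+p\nu$ with $\lambda_0\in F^m_f$ and $\nu\in M$. The class of $\nu$ in $(M/F^m_f)\otimes\kk$ is, up to a universal sign, $\theta(G)[\lambda_0]\in\Van^{m-1}(Y_\kk)$, where $[\lambda_0]$ is the class in $\Van^m(Y_\kk)$.
\item[\textup{(4)}] If $f$ is exceptional, then $\Phi\lambda=p^m\zeta\lambda$ for a root of unity $\zeta\in\overline\QQ_p$ and a nonzero $\lambda\in F^m_f\otimes\ZZ_p[\zeta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The two fibers of $X$ have the same Hodge numbers by hypothesis. The same then holds for $Y$: for $i+j<2m$ by Theorem~\ref{thm:rank}(1), for $i+j>2m$ by duality, and for $i+j=2m$ by the constancy of $\chi(\Omega^i)$. So the Hodge cohomology of $Y$ is free and commutes with base change. The Hodge--de Rham spectral sequences of $X$ and $Y$ degenerate, because they do over $\QQ_p$. By Theorem~\ref{thm:rank}(1), restriction in degree $2m$ is injective modulo $p$ on each graded piece. This gives (1).

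(2): The divisibility holds for all $i<p$ by \cite[\S8]{BO}, and $m+1<p$. The second assertion is the theorem of Katz and Messing \cite{KM}.

(3): Consider the smooth family $\div(f+tG)$ over $\ZZ_p[t]_{(p,t)}$. Its Hodge cohomology is free by the argument for (1). Thus $\lambda$ is the image of the value at $t=p$ of a section $\lambda(t)$ of the $m$-th step of the Hodge filtration. The crystalline identification of the fibers at $t=p$ and $t=0$ is the Taylor series of the Gauss--Manin connection. It sends $\lambda(p)$ to
\[
 \sum_{s\geq0}\frac{p^s}{s!}(\nabla_t^s\lambda)(0)\equiv\lambda(0)+p(\nabla_t\lambda)(0)\pmod{p^2},
\]
where we use $p\geq3$. The connection lowers the filtration by at most one, and it acts on the graded pieces by cup product with the Kodaira--Spencer class \cite[\S1.4]{Katz72}.

(4): By the crystalline comparison theorem \cite{Faltings}, the representation $\Van_p(Y_{\QQ_p})$ is crystalline. Its filtered module is $M[1/p]$, with Frobenius $p^{-m}\Phi$ and with $F^m_f[1/p]$ as the zeroth step. The Tate classes form a crystalline subrepresentation with finite image. Its filtered module is a nonzero subspace of the zeroth step, on which Frobenius has finite order. We take an eigenvector in this subspace.
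\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $c$ be the constant of Theorem~\ref{thm:rank} for $X_\kk$, and put $R:=\lceil cd^m\rceil$. We identify $\Gamma:=H^0(X,L^d)\otimes\FF_p$ with $H^0(X_{\FF_p},L^d)$. By Theorem~\ref{thm:mult} with $\delta=c/4$, we may discard the reductions for which some $\mu_r$ is at least $R/4$. Fix a lift $f$ of one of the remaining smooth reductions. The classes modulo $p^2$ above it correspond to the elements $G\bmod p$ of $\Gamma$ through $f'=f+pG$. We show that an exponentially small proportion of them contain an exceptional section.

Let $\zeta$ be a root of unity that is an eigenvalue of $p^{-m}\Phi$. Let $\mathfrak m$ be the maximal ideal of the discrete valuation ring $\mathcal O:=\ZZ_p[\zeta]$, and embed $\mathcal O/\mathfrak m$ in $\kk$. The module
\[
 \Lambda:=\{\lambda\in(F^m_f+pM)\otimes\mathcal O\mid\Phi\lambda=p^m\zeta\lambda\}
\]
is free of rank at most $R/4$. Put $W:=\Lambda\otimes_{\mathcal O}\kk$ and $U:=(M/F^m_f)\otimes\kk$. For $\lambda=\lambda_0+p\nu\in\Lambda$ with $\lambda_0\in F^m_f\otimes\mathcal O$, set
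\[
 \alpha(\lambda):=[\nu]\in U,\qquad\gamma(\lambda):=[\lambda_0]\in\Van^m(Y_\kk).
\]
These classes do not depend on the decomposition, since $F^m_f$ is a direct summand of $M$. They define linear maps on $W$. With the sign of Lemma~\ref{lem:crys}(3), put $\beta(G,w):=\pm\theta(G)\gamma(w)\in U$.

Now let $f'=f+pG$ be exceptional. Lemma~\ref{lem:crys}(4) provides such a $\zeta$ and an eigenvector $\lambda\in F^m_{f'}\otimes\mathcal O$, which we scale so that $\lambda\notin M\otimes\mathfrak m$. By Lemma~\ref{lem:crys}(3), we have $\lambda\in\Lambda$ and $\alpha(\lambda)=\beta(G,\lambda)$.

Suppose that $\gamma(\lambda)=0$. The filtrations of $f$ and $f'$ agree modulo $p$, so
\[
 \lambda\in F^{m+1}_{f'}\otimes\mathcal O+F^m_{f'}\otimes\mathfrak m.
\]
Lemma~\ref{lem:crys}(2) then gives $p^m\zeta\lambda=\Phi\lambda\in p^mM\otimes\mathfrak m$, contrary to our normalization. Hence $\gamma(\lambda)\neq0$, and $\beta(\,\cdot\,,\lambda)$ has rank at least $R$ by Theorem~\ref{thm:rank}(2).

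There are at most $b=O(d^n)$ choices of $\zeta$, and Lemma~\ref{lem:grid} applies to each. Since $p\geq3$, the proportion of the elements of $\Gamma$ that arise from exceptional sections is at most
\[
 b\cdot2^Rp^{-3R/4}\leq b\,(0.88)^R.
\]
This is $O(d^{-2m})$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~B]
We first recall that small sections equidistribute modulo a fixed integer (compare \cite[\S2.3]{Charles}).

\begin{lemma}\label{lem:equi}
Fix a prime $p$, and let $\rho$ be the rank of $H^0(X,L^d)$. As $d\to\infty$, each class modulo $p^2$ contains the proportion $(1+o(1))p^{-2\rho}$ of the sections of norm less than one, uniformly in the class.
\end{lemma}

\begin{proof}
The lattice $p^2H^0(X,L^d)$ has a fundamental parallelepiped of diameter at most $\tau:=p^2\rho\exp(-\varepsilon d)$. Comparing volumes, we find that the number of points of a coset in the open unit ball lies between $(1-\tau)^\rho$ and $(1+\tau)^\rho$ times a quantity independent of the coset. Since $\rho=O(d^n)$, we have $\rho\tau\to0$.
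\end{proof}

Let $E$ be the number field $H^0(X_\QQ,\mathcal O)$. Take a large prime $p$ that splits completely in $E$. Then $X_{\ZZ_p}$ is the disjoint union of $[E:\QQ]$ schemes $X_i$ satisfying the hypotheses of Theorem~A.

The proportion of the sections of $L^d$ on $(X_i)_{\FF_p}$ that define a smooth divisor tends to $\zeta_i(n+1)^{-1}$, where $\zeta_i$ is the zeta function of $(X_i)_{\FF_p}$. This is Poonen's theorem \cite[Theorem~1.1]{Poonen} when $L$ is very ample; see \cite{EW,Wang} for ample $L$. We have $\#X_i(\FF_{p^j})=O(p^{nj})$ uniformly in $p$ and $j$, so $\zeta_i(n+1)^{-1}=1-O(1/p)$. By Theorem~A and Lemma~\ref{lem:equi}, the small sections for which $Y$ is smooth and $\Van_p(Y_{\QQ_p})$ has no nonzero Tate class have lower density $1-O(1/p)$.

We check (2) and (3) for such a section. A cycle on $Y_\CC$ is algebraically equivalent to a cycle defined over $\overline\QQ$. The $p$-adic class of the latter is a Tate class, so it vanishes in $\Van_p(Y_{\QQ_p})$. By comparison with Betti cohomology, the class of the cycle is torsion in
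\[
 \Coker\bigl(H^{2m}(X(\CC),\ZZ)\to H^{2m}(Y(\CC),\ZZ)\bigr).
\]
The Lefschetz hyperplane theorem says that this map is injective with torsion-free cokernel. So the class is the restriction of an integral class, which is a Hodge class by injectivity. This proves (2). If $m=1$, then restriction is bijective on N\'eron--Severi groups by (2) and the Lefschetz $(1,1)$-theorem, and on $\Pic^0$ by the hyperplane theorem. This proves (3).

Properties (1)--(3) do not refer to $p$, and we may let $p\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~C]
The forms with coefficients in $\mathcal A$ represent each class modulo $p^2$ exactly once. By \cite[Theorem~1.1]{Poonen}, the proportion with smooth reduction tends to $\prod_{i=1}^{2m+2}(1-p^{-i})$, which exceeds $1/2$ because $p\geq3$. By Theorem~A for $\PP^{2m+1}_{\ZZ_p}$, the proportion of exceptional forms tends to zero. A Tate class over $\QQ$ is a Tate class over $\QQ_p$, so the remaining forms with smooth reduction satisfy (1). As in the preceding proof, the class of each $m$-dimensional subvariety is then an integer multiple of the class of a linear section, which has degree $d$.
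\end{proof}

\begin{remark}
The argument concerns $p$-adic Tate classes, and hence algebraic cycles. It does not exclude Hodge classes that are not known to be Tate classes.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton Univ. Press, 1978.

\bibitem{Brumer} A.~Brumer, \emph{The average rank of elliptic curves I}, Invent. Math. 109 (1992).

\bibitem{BK} A.~Bucur and K.~S. Kedlaya, \emph{The probability that a complete intersection is smooth}, J. Th\'eor. Nombres Bordeaux 24 (2012).

\bibitem{Charles} F.~Charles, \emph{Arithmetic ampleness and an arithmetic Bertini theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021); arXiv:1703.02481.

\bibitem{CS} E.~Costa and E.~C. Sert\"oz, \emph{Effective obstruction to lifting Tate classes from positive characteristic}, in Arithmetic Geometry, Number Theory, and Computation, Springer, 2021.

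\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil I, II}, Publ. Math. IH\'ES 43 (1974) and 52 (1980).

\bibitem{EJ} A.-S. Elsenhans and J.~Jahnel, \emph{The Picard group of a K3 surface and its reduction modulo $p$}, Algebra Number Theory 5 (2011).

\bibitem{EW} D.~Erman and M.~M. Wood, \emph{Semiample Bertini theorems over finite fields}, Duke Math. J. 164 (2015).

\bibitem{Faltings} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Green85} M.~Green, \emph{The period map for hypersurface sections of high degree of an arbitrary variety}, Compositio Math. 55 (1985).

\bibitem{Green88} M.~Green, \emph{A new proof of the explicit Noether--Lefschetz theorem}, J. Differential Geom. 27 (1988).

\bibitem{HLX} X.-D. Hou, K.~H. Leung and Q.~Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory 97 (2002).

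\bibitem{Ikoma} H.~Ikoma, \emph{A Bertini-type theorem for free arithmetic linear series}, Kyoto J. Math. 55 (2015).

\bibitem{Katz72} N.~M. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).

\bibitem{KatzBetti} N.~M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem{KM} N.~M. Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{vL} R.~van Luijk, \emph{K3 surfaces with Picard number one and infinitely many rational points}, Algebra Number Theory 1 (2007).

\bibitem{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem{Moriwaki} A.~Moriwaki, \emph{Arithmetic Bogomolov--Gieseker's inequality}, Amer. J. Math. 117 (1995).

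\bibitem{Otw} A.~Otwinowska, \emph{Sur la fonction de Hilbert des alg\`ebres gradu\'ees de dimension $0$}, J. Reine Angew. Math. 545 (2002).

\bibitem{Poonen} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem{Shioda} T.~Shioda, \emph{On the Picard number of a complex projective variety}, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).

\bibitem{Sombra} M.~Sombra, \emph{Bounds for the Hilbert function of polynomial ideals and for the degrees in the Nullstellensatz}, J. Pure Appl. Algebra 117/118 (1997).

\bibitem{Terasoma} T.~Terasoma, \emph{Complete intersections with middle Picard number $1$ defined over $\QQ$}, Math. Z. 189 (1985).

\bibitem{Voisin} C.~Voisin, \emph{Une pr\'ecision concernant le th\'eor\`eme de Noether}, Math. Ann. 280 (1988).

\bibitem{Wang} X.~Wang, \emph{On the Bertini regularity theorem for arithmetic varieties}, J. \'Ec. polytech. Math. 9 (2022).

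\bibitem{Zhang} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
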